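\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{ex}[teo]{Example}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{teo}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title{The degree of locally factorial Fano varieties}
\author{Claude}
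\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

By a Fano variety we mean a normal complex projective variety $X$ on which $-K_X$ is an ample Cartier divisor. If $X$ has dimension $d$, its degree is the integer $(-K_X)^d$. In each dimension the degree is bounded: this is due to J.~Koll\'ar, Y.~Miyaoka and S.~Mori for smooth varieties \cite{KMM92}, and to C.~Hacon, J.~McKernan and C.~Xu for log terminal ones \cite{HMX14}. Much less is known about how fast it can grow with $d$.

In the toric case the growth is governed by the Picard number $\rho$. O.~Debarre proved that a smooth toric Fano variety with $\rho>1$ has degree at most $d!\,d^{d\rho}$ \cite{De03}. Starting from an example of V.~Batyrev \cite{Ba82}, he also built towers of projective bundles whose degree is roughly $d^{d\rho}$ \cite{De99}. B.~Pasquier extended the upper bound to locally factorial horospherical Fano varieties: in rank $n\le d$ their degree is at most $d!\,d^{d\rho+n}$ when $\rho>1$ \cite{Pa08}. He asked whether this remains true for spherical varieties. Both proofs take place on a polytope, so they depend on the group action.

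Here we keep Pasquier's hypothesis of local factoriality and remove the group altogether. We assume log terminal singularities, which are automatic in his setting. For each fixed $\rho$ we find the order of growth of the logarithm of the largest degree. The table compares the answer with the earlier results.

\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
log terminal Fano varieties & Picard number & $\log$ of the largest degree & \\
\hline\hline
smooth, toric & $\rho$ & $d\log d$ & \cite{De03}\\ \hline
locally factorial, horospherical & $\rho$ & $d\log d$ & \cite{Pa08}\\ \hline
$\Q$-factorial, toric & $1$ & $2^d$ & \cite{Ni07}\\ \hline
locally factorial & $\rho$ & $d^{\rho}\log d$ & Corollary \ref{growth}\\ \hline
\end{tabular}
\end{center}

The third line shows that the Picard number has little influence when Weil divisors need not be Cartier. For $\rho=1$, the last line goes back to Z.~Ran and H.~Clemens, under mild assumptions on the singularities \cite{RC00}; theirs is the work closest to ours. For $\rho\ge2$ we know of no earlier bound of the form $\exp(d^{O(1)})$ in the singular case. The theorem of C.~Birkar \cite{Bi21} and its recent quantitative form by P.~Bie, P.~Du and Z.~Yu \cite{BDY26} allow more general singularities, but they concern a fixed dimension.\\

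Part~1 sets the notation and states the results that we quote.

In Part~2 we bound the singularities of anticanonical divisors. Lower bounds for log canonical thresholds exist in great generality \cite{Bi21}. We need one that is polynomial in the degree, with an exponent independent of the dimension.

\begin{teo}\label{alpha}
Let $Z$ be a log terminal Fano variety of dimension $g$ and degree $v$. For every effective $\Q$-divisor $D\sim_\Q-K_Z$,
$$\lct(Z,D)>(2g)^{-10g}\,v^{-3}.$$
\end{teo}

Part~3 uses this estimate to prove the upper bound.

\begin{teo}\label{upper}
Let $X$ be a locally factorial, log terminal Fano variety of dimension $d\ge2$ and Picard number $\rho$. Then
$$(-K_X)^d\le d^{\,(10d)^\rho}.$$
\end{teo}

Part~4 shows that the exponent $d^\rho$ cannot be avoided, even with terminal singularities.

\begin{teo}\label{lower}
Let $\rho\ge2$ and $d\ge56\rho$, and put $m=d/(56\rho)$. There is a locally factorial, terminal Fano variety $X$ of dimension $d$ and Picard number $\rho$ such that
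$$(-K_X)^d\ge m^{\,m^\rho}.$$
It is a complete intersection in a smooth projective toric variety. If the Picard number is not prescribed, then for every $d\ge20$ there is such a variety of degree at least $2^{2^{d/25}}$.
\end{teo}

Together with the example of $\PP^d$ for $\rho=1$, these two theorems give the main result.

\begin{cor}\label{growth}
Let $V(d,\rho)$ be the largest degree of a locally factorial, log terminal Fano variety of dimension $d$ and Picard number $\rho$. For every $\rho\ge1$ there are constants $c_\rho,C_\rho>0$ such that, for all large $d$,
$$c_\rho\,d^\rho\log d\ \le\ \log V(d,\rho)\ \le\ C_\rho\,d^\rho\log d.$$
\end{cor}

So the bounds of Debarre and Pasquier fail for locally factorial varieties in every Picard number $\rho\ge2$. Nevertheless, for fixed $\rho$ the logarithm of the degree still grows polynomially.

The proof of Theorem~\ref{upper} builds linearly independent integral movable curve classes, one at a time. The sum of the classes already built determines a foliation with algebraic leaves, and an argument of Ran--Clemens type bounds the degree of the leaves. If the general leaf is not dense, Theorem~\ref{alpha} lets us find a new class of controlled degree which moves in the space of leaves. Each step multiplies the logarithm of the degree by $O(d)$, and there are at most $\rho$ steps. The examples lose the same factor at each stage of a tower.\\

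Two questions are not settled here. Theorem~\ref{upper} applies to smooth Fano varieties, but our examples are singular, and we do not know whether smooth ones satisfy a bound of the form $d^{O(d\rho)}$. Nor do we bound the Picard number, which is the subject of Pasquier's second theorem.

\section{Notation}\label{notation}

We work over $\C$ and follow \cite{KM98} for singularities of pairs. The log discrepancy of a prime divisor $E$ over $Z$ is written $A_Z(E)$. The log canonical threshold $\lct(Z,D)$ of a nonzero effective $\Q$-Cartier divisor on a log terminal variety is the minimum of $A_Z(E)/\ord_E(D)$. When $K_Z$ is Cartier, the numbers $A_Z(E)$ are integers.

We use three general results. The first is a special case of \cite[Th.~5.8]{Ko97}.

\begin{teo}\label{bpf}
If $Z$ is a log terminal Fano variety of dimension $g$, then $|-mK_Z|$ has no base point for $m\ge g^2$.
\end{teo}

\begin{teo}[\cite{MM86}, {\cite[II.5.8]{Ko96}}]\label{MM}
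Let $Y$ be a normal projective variety, $N$ a nef divisor, and $C$ an irreducible curve in the smooth locus with $K_Y\cdot C<0$. Through each point of $C$ there is a rational curve $\Gamma$ with
$$N\cdot\Gamma\le2\dim Y\,\frac{N\cdot C}{-K_Y\cdot C}.$$
\end{teo}

The third is the positivity in the canonical bundle formula: the discriminant is effective and the moduli part is nef.

\begin{teo}[\cite{Ka98}, {\cite[Th.~0.2]{Am04}}]\label{cbf}
Let $f:V\to\Gamma$ be a surjective morphism with connected fibres from a normal projective variety to a smooth curve. Let $\Delta$ be an effective $\Q$-divisor such that $K_V+\Delta\sim_\Q f^*(K_\Gamma+D)$ and $(V,\Delta)$ is klt over the generic point of $\Gamma$. Then $\deg D\ge0$.
\end{teo}

For the rest of this part, $X$ is a locally factorial, log terminal Fano variety of dimension $d\ge2$, and $L=-K_X$. By \cite[Cor.~1.3.2]{BCHM10}, $X$ is a Mori dream space. We fix effective divisors $D_1,\dots,D_s$ which generate its effective cone.

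\begin{defi}
A numerical class of curves $\gamma$ on $X$ is \emph{movable} if $D\cdot\gamma\ge0$ for every effective divisor $D$. It is \emph{integral} if $D\cdot\gamma\in\Z$ for every Cartier divisor $D$, and hence for every Weil divisor. Its \emph{degree} is $L\cdot\gamma$.
\end{defi}

\begin{ex}\label{classes}
Let $S\subset X$ be an irreducible subvariety of dimension $m\ge1$ contained in no $D_i$. Then $L^{m-1}\cdot S$ is a nonzero integral movable class, of degree $L^m\cdot S$.
\end{ex}

A movable class $\alpha$ gives a slope $\mu(\mathcal E)=c_1(\mathcal E)\cdot\alpha/\operatorname{rk}\mathcal E$ for torsion-free sheaves. Harder--Narasimhan filtrations exist, and we denote the extreme slopes by $\mu_{\max}$ and $\mu_{\min}$. For reflexive symmetric powers one has $\mu_{\max}(\operatorname{Sym}^k\mathcal E^*)=-k\mu_{\min}(\mathcal E)$; see \cite{GKP16} or \cite[\S2]{CP19}. In the next statement, (i) is the algebraicity theorem of F.~Campana and M.~P\u aun \cite{CP19} in the form of \cite[Prop.~2.2]{Ou23}, and (ii) is \cite[Th.~1.10]{Ou23}.

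\begin{teo}\label{foliations}
Let $\cF\subset T_X$ be a saturated subsheaf of rank strictly between $0$ and $d$.\\
(i) If $\mu_{\min}(\cF)>0\ge\mu_{\max}(T_X/\cF)$ for some movable class, then $\cF$ is the foliation induced by a dominant rational map $f:X\dashrightarrow B$.\\
(ii) Suppose that $\cF$ is induced by $f$. Let $\Delta$ be an effective $\Q$-divisor with no component dominating $B$, such that $(X,\Delta)$ is log canonical and $-(K_X+\Delta)$ is nef. Then $c_1(T_X/\cF)-\Delta$ is pseudo-effective.
\end{teo}

\section{Log canonical thresholds}

Theorem~\ref{alpha} will follow from an estimate for integral divisors.

\begin{prop}\label{lct}
Let $Z$ be a log terminal projective variety of dimension $g\ge2$ with $K_Z$ Cartier. Let $P$ be an ample Cartier divisor such that $|P|$, $|P+K_Z|$ and $|P-K_Z|$ have no base point, and put $b=(6g+8)^gP^g$. Then
$$\lct(Z,R)\ge\frac1{2b^2}\qquad\text{for every }R\in|P|.$$
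\end{prop}

We put $R$ in a pencil and compare its threshold with an exponent of the monodromy, as B.~Malgrange and A.~Varchenko did for isolated singularities \cite{Ma74,Va82}; see also \cite[\S9]{Ko97}. The denominator of this exponent is then controlled by a Betti number.

Fix a prime divisor $E_0$ over $Z$ computing $\lct(Z,R)$, and a section $\sigma_g\in H^0(Z,P)$ defining $R$. Choose general sections $\sigma_0,\dots,\sigma_{g-1}$ of $P$. Then $[\sigma_0:\dots:\sigma_g]$ is a finite morphism $Z\to\PP^g$. Put $y_i=\sigma_i/\sigma_0$ and
$$J=\sigma_0^{g+1}\,dy_1\wedge\dots\wedge dy_g\in H^0(Z,K_Z+(g+1)P).$$
Choose a nonzero $\tau\in H^0(Z,P-K_Z)$, and set
$$h=J\tau\in H^0(Z,(g+2)P),\qquad u=h/\sigma_0^{g+2},\qquad U=\{h\,\sigma_0\cdots\sigma_g\ne0\}.$$
By purity of the branch locus, $y=(y_1,\dots,y_g):U\to\C^g$ is \'etale. The map $(y,u):U\to(\C^*)^{g+1}$ is finite.

\begin{lem}\label{betti}
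For every $t\in\C$, the sum of the Betti numbers of $U_t=U\cap\{y_g=t\}$ is at most $b$.
\end{lem}

\begin{proof}
For an affine subspace $\Lambda\subset\C^g$ of dimension $j$, put $U_\Lambda=y^{-1}(\Lambda)\subset U$. If it is not empty, it is smooth and affine, of pure dimension $j$.\\

Step 1. We show that $|\chi(U_\Lambda)|\le(3g+4)^gP^g$, by counting the zeros of a logarithmic form as in \cite{Hu13}. Take a smooth compactification of $U_\Lambda$ with simple normal crossing boundary $\partial$, and let
$$\theta=c_0\frac{du}u+\sum_{i=1}^gc_i\frac{dy_i}{y_i}$$
with general constants $c_i$. Since $(y,u)$ is proper, along each component of $\partial$ one of the functions $u,y_i$ has a zero or a pole. So $\theta$ has a nonzero residue along each component, and as a section of $\Omega^1(\log\partial)$ it vanishes nowhere on $\partial$. Its zero scheme is complete and affine, hence finite. The length of this scheme is $c_j(\Omega^1(\log\partial))=(-1)^j\chi(U_\Lambda)$.

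On the smooth locus of $Z$, the twisted forms $h\sigma_0\,du/u$ and $\sigma_0^g\bigwedge_{k\ne i}dy_k$ are regular. Multiplying their exterior product by $\tau$, we see that $h^2u^{-1}\,\partial u/\partial y_i$ is a regular section of $(2g+4)P$; it extends to $Z$ by normality. Therefore $h^2\sigma_1\cdots\sigma_g\,\theta(\xi)$ is a regular section of $(3g+4)P$ for every constant vector field $\xi$ on $\C^g$.

The zero scheme above is thus cut out in $U$ by $g-j$ sections of $P$, which are the equations of $\Lambda$, and by $j$ sections of $(3g+4)P$. By B\'ezout's inequality \cite[Th.~12.2]{Fu98}, its length is at most $(3g+4)^jP^g$.\\

Step 2. Let $\beta(\Lambda)$ be the sum of the Betti numbers of $U_\Lambda$. Suppose $j\ge1$, and let $\Lambda'$ be a general hyperplane of $\Lambda$. The Lefschetz theorem for quasi-finite maps \cite[II.1.2]{GM88} gives $b_i(U_\Lambda)\le b_i(U_{\Lambda'})$ for $i<j$. Also $b_i(U_\Lambda)=0$ for $i>j$, because $U_\Lambda$ is affine. Hence
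$$\beta(\Lambda)\le|\chi(U_\Lambda)|+2\beta(\Lambda').$$
By induction, $\beta(\Lambda)\le(2^{j+1}-1)(3g+4)^gP^g$. The lemma is the case $j=g-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lct}]
Let $Y\to Z$ be a resolution which is an isomorphism over $U$, on which $E_0$ appears, and on which $y_g$ becomes a morphism $f:Y\to\PP^1$. Let $\eta$ be a general section of $K_Z+P$, and consider the rational $g$-form $\omega=\eta/\sigma_0$. For every prime divisor $E\subset Y$,
$$\ord_E\omega=A_Z(E)-1+\ord_E\eta-\ord_E\sigma_0.$$

Step 1. By Bertini's theorem the pair $(Z,\operatorname{div}\sigma_0)$ is purely log terminal. So the integer $A_Z(E)-\ord_E\sigma_0$ is positive, unless $E$ is a component of $\operatorname{div}\sigma_0$, in which case $f(E)=\infty$. Thus $\omega$ is holomorphic on $f^{-1}(\C)$. For a small $r>0$, let $\lambda_0$ be the supremum of the real numbers $\lambda$ for which
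$$I(\lambda)=\int_{|f|<r}|f|^{-2\lambda}\,|\omega\wedge\overline\omega|$$
is finite. Since $\omega$ is holomorphic and $f$ is proper, $\lambda_0>0$. The sections $\eta$ and $\sigma_0$ do not vanish along the centre of $E_0$. So $\ord_{E_0}\omega=A_Z(E_0)-1$ and $\ord_{E_0}f=\ord_{E_0}R$, which gives
$$0<\lambda_0\le\lct(Z,R).$$

Step 2. On a smooth fibre $Y_t$, the form $\omega_t=(\omega/df)|_{Y_t}$ is holomorphic. By Fubini's theorem, $I(\lambda)$ is a constant multiple of
\begin{equation}\label{fubini}
\int_{|t|<r}|t|^{-2\lambda}\,\|\omega_t\|^2\,|dt\wedge d\overline t|,
\end{equation}
where $\|\omega_t\|$ is the $L^2$ norm, that is, the Hodge norm.

Over a dense Zariski open subset of $\C$, the set $U_t$ is dense in $Y_t$, and the kernels of the restriction maps
$$H^{g-1}(Y_t,\Q)\longrightarrow H^{g-1}(U_t,\Q)$$
form a subvariation of Hodge structures with no component of type $(g-1,0)$ \cite[\S3.2]{Del71}. Let $\mathbb V$ be its orthogonal complement for a polarization. Then $\mathbb V$ is a polarized variation of $\Q$-Hodge structures which contains the classes $\omega_t$. By Lemma~\ref{betti}, its rank is at most $b$.\\

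Step 3. Let $c(t)$ be the vector of coordinates of $\omega_t$ in a multivalued flat frame of $\mathbb V$ near $t=0$. The Gauss--Manin connection is regular and its monodromy is quasi-unipotent \cite{Del70}. So $c(t)$ has a convergent expansion in terms $t^\mu(\log t)^k$, where $k$ is bounded, the exponents $\mu$ are rational and bounded below, and each $e^{2\pi i\mu}$ is an eigenvalue of the local monodromy of $\mathbb V$ or of its inverse. Let $\mu_0$ be the smallest exponent that occurs.

We apply W.~Schmid's norm estimates \cite[Th.~6.6]{Sc73} to the flat frame and to its dual. They show that, on a sector near $0$, the Hodge norm agrees with the Euclidean norm of the coordinates up to powers of $\log(1/|t|)$. Hence $\|\omega_t\|$ agrees with $|t|^{\mu_0}$ up to such powers, and \eqref{fubini} gives $\lambda_0=\mu_0+1$.

Let $m$ be the denominator of $\lambda_0$. A primitive $m$-th root of unity is then an eigenvalue of a rational matrix of size at most $b$, so Euler's function satisfies $\varphi(m)\le b$. Since $m\le2\varphi(m)^2$, we obtain $\lambda_0\ge1/m\ge1/(2b^2)$.
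\end{proof}

We pass to $\Q$-divisors by the familiar device of a finite projection to projective space.

\begin{proof}[Proof of Theorem \ref{alpha}]
If $g=1$, then $Z=\PP^1$ and the statement is clear. Suppose $g\ge2$. By Theorem~\ref{bpf}, there is a finite morphism $\phi:Z\to\PP^g$ with $\phi^*\cO(1)=-g^2K_Z$. Its ramification divisor $R$ belongs to $|P|$, where $P=-((g+1)g^2-1)K_Z$. By Theorem~\ref{bpf} again, Proposition~\ref{lct} applies to $P$, and
$$b\le\bigl((6g+8)(g+1)g^2\bigr)^gv\le(2g)^{4g}v.$$

The divisor $\phi_*D$ has degree $\delta=g^{2g-2}v$. So $\delta^{-1}\phi_*D$ has multiplicity at most $1$ everywhere, and $(\PP^g,\delta^{-1}\phi_*D)$ is log canonical. We pull this pair back to $Z$ \cite[Prop.~5.20]{KM98} and use $D\le\phi^*\phi_*D$. For every prime divisor $E$ over $Z$, we obtain
$$\delta^{-1}\ord_ED\le A_Z(E)+\ord_ER\le(1+2b^2)\,A_Z(E).$$
Finally, $\delta(1+2b^2)\le3g^{2g-2}(2g)^{8g}v^3<(2g)^{10g}v^3$.
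\end{proof}

\section{Bounding the degree}

Throughout this part, $X$ is as in Theorem~\ref{upper} and $L=-K_X$. Two estimates are needed. The first bounds the degree of a subvariety in terms of a curve class, and the second goes the other way.

\subsection{The degree of the leaves}

The following lemma transposes to foliations the idea of Ran and Clemens \cite{RC00}, that positive slopes limit the order of vanishing of sections.

\begin{lem}\label{leaves}
Let $\alpha$ be a nonzero integral movable class of degree $\delta$. Let $\cF\subset T_X$ be a foliation of rank $g\ge1$ with algebraic leaves, possibly $T_X$ itself, such that $\mu_{\min}(\cF)>0$ with respect to $\alpha$. Then the closure $G$ of a general leaf satisfies
$$L^g\cdot G\le(3d\delta)^d.$$
\end{lem}

\begin{proof}
Since $X$ is locally factorial, $c_1(\mathcal E)\cdot\alpha$ is an integer for every torsion-free sheaf $\mathcal E$. Hence $\mu_{\min}(\cF)\ge1/d$.

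We work on the open set where $X$ is smooth and $\cF$ is a subbundle. Its complement has codimension at least $2$, so first Chern classes can be computed there. Fix $m\ge1$. Let $\cK_0=H^0(X,mL)\otimes\cO$, and for $k\ge1$ let $\cK_k$ be the kernel of the map from $\cK_0$ to the bundle of $(k-1)$-jets of $mL$ along $\cF$. This decreasing sequence of saturated subsheaves stabilizes at some $\cK_\infty$, and there are inclusions
$$\cK_k/\cK_{k+1}\subset\operatorname{Sym}^k\cF^*\otimes\cO(mL).$$
Let $r_k$ be the rank of $\cK_k/\cK_{k+1}$. As $\cK_\infty$ is a subsheaf of a trivial bundle, $c_1(\cK_\infty)\cdot\alpha\le0$. Therefore
$$0\le\sum_kc_1(\cK_k/\cK_{k+1})\cdot\alpha\le\sum_kr_k\Bigl(m\delta-\frac kd\Bigr).$$
So the indices $k\le2dm\delta$ account for at least half of $\sum r_k$. Since $r_k\le\binom{k+g-1}{g-1}$,
$$\sum_kr_k\le2\binom{2dm\delta+g}{g}.$$

Let $x$ be a very general point, and $G$ the closure of its leaf. For every $m$, the fibre of $\cK_\infty$ at $x$ consists of the sections that vanish on $G$. Since $L$ is ample, $\sum r_k=h^0(G,mL)$ for large $m$. Letting $m$ tend to infinity, we obtain $L^g\cdot G\le2(2d\delta)^g\le(3d\delta)^d$.
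\end{proof}

\subsection{Horizontal curve classes}

\begin{prop}\label{horizontal}
Let $f:X\dashrightarrow B$ be a dominant rational map with irreducible general fibre, where $0<\dim B<d$. Suppose that $f$ is defined by a linear subsystem of $|H|$ without fixed component. Let $G$ be the closure of a general fibre, $g$ its dimension, and $v=L^g\cdot G$. Then there is an integral movable class $\gamma$ such that
$$H\cdot\gamma>0\qquad\text{and}\qquad L\cdot\gamma\le(2d)^{11d}\,v^4.$$
\end{prop}

On a smooth variety, horizontal curves come from the relative bend-and-break of \cite{KMM92}. Here those curves could fall into the singular locus, so we apply bend-and-break on the base instead. The use of thresholds on the fibres in Step~3 is in the spirit of C.~Jiang's volume bounds for threefolds \cite{Ji21}.

\begin{proof}
If $H\cdot L^{g-1}\cdot G>0$, we take $\gamma=L^{g-1}\cdot G$, which has degree $v$ (Example~\ref{classes}). From now on we assume $H\cdot L^{g-1}\cdot G=0$, and we put $q=\dim B=d-g$.\\

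Step 1. We make $f$ a morphism. A member of the linear system which does not contain $G$ is disjoint from $G$. So $G$ lies in the complement $W$ of the base locus, and it is a general fibre of the morphism $W\to B$. In particular $G$ is log terminal and $-K_G=L|_G$. It is a Fano variety of degree $v$, to which Theorem~\ref{alpha} applies. Put
$$\varepsilon=(2d)^{-10d}v^{-3}.$$

Run a minimal model program for $H$ on the Mori dream space $X$. At each step the negative curves lie in the base locus of the transformed linear system, which has codimension at least $2$. So we obtain a birational map $X\dashrightarrow X'$ to a $\Q$-factorial projective variety, which is an isomorphism in codimension $1$ and on $W$, such that the transform $H'$ of $H$ is semiample. Let $f':X'\to B'$ be the contraction defined by $H'$, and let $L'=-K_{X'}$. The map $f$ factors through $f'$, and $f'$ contracts $G$ because $H$ is trivial on $G$. Hence $f$ and $f'$ have the same general fibres, and $B'$ is birational to $B$.\\

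Step 2. We define a nef divisor on the base. Using the Hilbert scheme of $X$, choose a resolution $\widehat B\to B'$ over which the general fibres $G\subset X$ extend to a flat family $\cG\subset X\times\widehat B$. Let $N$ be the direct image of $L^{g+1}\cdot[\cG]$ on $\widehat B$. For an irreducible curve $\Gamma\subset\widehat B$, let $\cG_\Gamma$ be the pullback of $\cG$ to the normalization of $\Gamma$. Then
$$N\cdot\Gamma=L^{g+1}\cdot\cG_\Gamma\ge0,$$
so $N$ is nef.

Let $B^\circ$ be a dense open set common to $B$, $B'$ and $\widehat B$, over which the fibres are general in all the above senses and lie in no $D_i$. If $\Gamma$ meets $B^\circ$, then $\cG_\Gamma$ is integral and maps birationally onto a subvariety $S_\Gamma\subset X$ of dimension $g+1$. In this case $N\cdot\Gamma=L^{g+1}\cdot S_\Gamma>0$.\\

Step 3. Let $\Gamma_0\subset B'$ be the intersection of $q-1$ general very ample divisors. It is a smooth curve which meets $B^\circ$, and it lies in the open set where $B'$ is smooth and isomorphic to $\widehat B$. Put $\kappa=-K_{\widehat B}\cdot\Gamma_0$. We claim that
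\begin{equation}\label{key}
0<N\cdot\Gamma_0\le(g+1)\,v\,\kappa/\varepsilon.
\end{equation}

Let $t$ be a rational number with $0<t<N\cdot\Gamma_0/((g+1)v)$. On any variety over $\Gamma_0$, write $F$ for the fibre over a fixed general point. On $\cG_{\Gamma_0}$ the divisors $L$ and $F$ are nef, and $L^{g+1}>(g+1)\,L^g\cdot tF$. By Siu's inequality \cite[Th.~2.2.15]{La04}, $L-tF$ is big.

By Bertini's theorem, $V=f'^{-1}(\Gamma_0)$ is a normal variety. It is birational to $\cG_{\Gamma_0}$ over $\Gamma_0$. Since $L$ is nef, the negativity lemma shows that, on a fixed common resolution of $X$ and $X'$, the pullback of $L'$ is the pullback of $L$ plus an effective divisor. That divisor does not contain the strict transform of $V$, because $\Gamma_0$ is general. Hence $L'|_V-tF$ is big, and there is an effective $\Q$-divisor
$$\Delta_1\sim_\Q L'|_V-tF.$$
On a general fibre $G$ of $V\to\Gamma_0$ we have $\Delta_1|_G\sim_\Q-K_G$. By Theorem~\ref{alpha}, the pair $(V,\varepsilon\Delta_1)$ is klt over the generic point of $\Gamma_0$.

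Take a general member of $|mL|$ with $m$ large, transform it to $X'$, restrict it to $V$ and divide it by $m$. This gives an effective divisor $\Delta_2\sim_\Q L'|_V$. Put $\Delta=\varepsilon\Delta_1+(1-\varepsilon)\Delta_2$. The general fibres lie in $W$, where the transformed system has no base point, so $(V,\Delta)$ is still klt over the generic point. By adjunction,
$$K_V\sim_\Q-L'|_V+f'^*\bigl(K_{\Gamma_0}-K_{B'}|_{\Gamma_0}\bigr).$$
Thus $K_V+\Delta\sim_\Q f'^*(K_{\Gamma_0}+D)$ with $\deg D=\kappa-\varepsilon t$. Theorem~\ref{cbf} gives $t\le\kappa/\varepsilon$, which proves \eqref{key}.\\

Step 4. By \eqref{key} we have $\kappa>0$, so Theorem~\ref{MM} applies to $\widehat B$, $N$ and $\Gamma_0$. It yields a curve $\Gamma$ through a point of $\Gamma_0\cap B^\circ$ such that
$$N\cdot\Gamma\le2q(g+1)\,v/\varepsilon\le(2d)^{11d}v^4.$$
The class $\gamma=L^g\cdot S_\Gamma$ is integral and movable by Example~\ref{classes}, and its degree is $N\cdot\Gamma$. The map $f$ is not constant on $S_\Gamma$, so some member of $|H|$ cuts out a nonzero effective divisor on $S_\Gamma$. Therefore $H\cdot\gamma>0$.
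\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Put $w_j=(6d^2)^{(10d)^{j-1}}$. Consider families of linearly independent integral movable classes $\gamma_1,\dots,\gamma_j$ such that
\begin{equation}\label{induction}
3d\;L\cdot(\gamma_1+\dots+\gamma_j)\le w_j.
\end{equation}
Such a family exists for $j=1$. Indeed, a general complete intersection curve lies in the smooth locus of $X$, and Theorem~\ref{MM} with $N=L$ gives a curve of degree at most $2d$ through a point outside the $D_i$. Take a family with $j$ maximal. Then $j\le\rho$.

Let $\alpha=\gamma_1+\dots+\gamma_j$. Let $\cF$ be the largest term of the Harder--Narasimhan filtration of $T_X$ with respect to $\alpha$ whose graded pieces all have positive slope. It is nonzero because $c_1(T_X)\cdot\alpha>0$.

Suppose that $\cF\ne T_X$. By Theorem~\ref{foliations}(i), $\cF$ is induced by a rational map $f:X\dashrightarrow B$, which we may choose with irreducible general fibre. Let $H$ be a general member of a linear system without fixed component defining $f$. Theorem~\ref{foliations}(ii) applies to $\Delta=cH$ for a small rational $c>0$, and gives
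$$c\,H\cdot\alpha\le c_1(T_X/\cF)\cdot\alpha\le0.$$
Hence $H\cdot\gamma_i=0$ for all $i\le j$. By Lemma~\ref{leaves}, the closure of a general fibre of $f$ has degree $v\le w_j^{\,d}$. Proposition~\ref{horizontal} then provides an integral movable class $\gamma_{j+1}$ with $H\cdot\gamma_{j+1}>0$, which is therefore independent of $\gamma_1,\dots,\gamma_j$. Since $w_j\ge(2d)^2$ and $d\ge2$,
$$3d\;L\cdot(\alpha+\gamma_{j+1})\le w_j+3d\,(2d)^{11d}w_j^{\,4d}\le(3d+1)\,w_j^{\,19d/2}\le w_j^{\,10d}=w_{j+1}.$$
This contradicts the maximality of $j$.

So $\cF=T_X$. Lemma~\ref{leaves} and \eqref{induction} now give
$$(-K_X)^d\le w_\rho^{\,d}=(6d^2)^{d(10d)^{\rho-1}}\le d^{\,(10d)^\rho}.\qedhere$$
\end{proof}

\section{Fano varieties of large degree}

We fix an integer $a\ge2$ and put $k=a^2$. Like the examples of Batyrev and Debarre, ours are towers in which each stage is twisted by a $\C^*$-action on the previous one. The new feature is that equations are imposed at each stage. They raise the largest weight of the action to the power $k$, and they keep the large weights out of the canonical class. We first construct the Cox ring.

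\subsection{A hypersurface with large weights}

Consider the $3k+5$ variables
$$u_1,\dots,u_{2k+2},\ x_{-1},\ x_0,\ x_1,\dots,x_{k+1},$$
in this order, with the following weights.
\begin{center}
\begin{tabular}{|c||c|c|c|c|}
\hline
variable & $u_i$ & $x_{-1},\ x_0$ & $x_j$ \ ($1\le j\le k$) & $x_{k+1}$\\ \hline
weight & $0$ & $1$ & $a^j$ & $a^k$\\ \hline
\end{tabular}
\end{center}
Let $\cM$ be the set of monomials of degree $3k+1$ that have the same weight as $x_1\cdots x_{k+1}$. If $\nu$ assigns a nonnegative integer to each variable, we extend it additively to monomials. We write $|\nu|$ for the sum of its values on the variables, and $\nu(\cM)$ for its minimum on $\cM$.

\begin{lem}\label{monomials}
If $|\nu|\ge2$, then $\nu(\cM)\le|\nu|-2$.
\end{lem}

\begin{proof}
Let $\Sigma$ consist of the first two variables on which $\nu$ is positive, or of the only such variable. The values of $\nu$ on $\Sigma$ add up to at least $2$.

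In the product $x_1\cdots x_{k+1}$, replace each factor $x_j\in\Sigma$ by the power of $x_i$ that has the same weight, where $i<j$ is the largest index with $x_i\notin\Sigma$. We have $i\ge j-2$, so the exponent is an integer between $1$ and $a^2=k$. Also $\nu(x_i)=0$, because $x_i$ precedes an element of $\Sigma$ without belonging to $\Sigma$. The resulting monomial has degree between $k+1$ and $3k-1$. Multiply it by distinct variables $u_i\notin\Sigma$ until the degree is $3k+1$; at least $2k$ of them are available.

We obtain an element of $\cM$ in which the variables of $\Sigma$ do not occur, and in which every other variable with $\nu>0$ occurs at most once.
\end{proof}

\begin{prop}\label{hypersurface}
Let $h_1,h_2,h_3$ be general linear combinations of the elements of $\cM$, and let
$$R_1=\C[u,x,s_1,s_2,s_3]/(s_1h_1+s_2h_2+s_3h_3).$$
Then $R_1$ is factorial, $Z=\Spec R_1$ is terminal, and any two of the variables $u_i,x_j$ are coprime in $R_1$.
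\end{prop}

\begin{proof}
Apply Lemma~\ref{monomials} to the indicator function of two variables: some element of $\cM$ involves neither of them. So the zero set of $\cM$ has codimension at least $3$ in $\mathbb A=\Spec\C[u,x]$, and so does the zero set $C$ of $(h_1,h_2,h_3)$. Over $\mathbb A\setminus C$, the hypersurface $Z$ is a vector bundle of rank $2$, and the preimage of $C$ has codimension at least $2$ in $Z$. Hence $Z$ is irreducible and normal, with trivial class group. Its equation is not in the ideal generated by two of the variables $u_i,x_j$, so these are coprime in $R_1$.

Let $\widetilde{\mathbb A}\to\mathbb A$ be a projective birational toric morphism, with $\widetilde{\mathbb A}$ smooth, which makes the ideal generated by $\cM$ invertible. Let $E_\nu$ be the toric divisors of $\widetilde{\mathbb A}$, indexed by their primitive vectors. The exceptional locus is the union of the $E_\nu$ with $|\nu|\ge2$, and $\nu(\cM)=0$ when $|\nu|=1$. After removing the fixed part $\sum\nu(\cM)E_\nu$, the $h_i$ become general sections $\tilde h_i$ of a free linear system. Their divisors are smooth and transversal, so
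$$\widetilde Z=\{s_1\tilde h_1+s_2\tilde h_2+s_3\tilde h_3=0\}\subset\widetilde{\mathbb A}\times\C^3$$
is smooth. It is a resolution of $Z$, and an isomorphism away from the $E_\nu$ with $|\nu|\ge2$. By adjunction,
$$K_{\widetilde Z/Z}=\sum_{|\nu|\ge2}\bigl(|\nu|-1-\nu(\cM)\bigr)\,E_\nu|_{\widetilde Z}.$$
All the coefficients are positive by Lemma~\ref{monomials}, so $Z$ is terminal.
\end{proof}

\begin{rem}
The projectivization of $Z$ is a Fano hypersurface of dimension $g=3k+6$ and degree $6^g(3k+2)$. Taking for $\nu$ the vector of weights, we find a divisor of log discrepancy $2$ along which $x_k$ vanishes to order $a^k$. So the hyperplane section $\{x_k=0\}$ has threshold at most $2k^{-k/2}$. A factor of the form $g^{-cg}$ is therefore necessary in Theorem~\ref{alpha}.
\end{rem}

\subsection{The tower}

The later stages use a single operation on rings.

\begin{lem}\label{suspension}
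Let $R$ be a factorial domain of finite type over $\C$ such that $\Spec R$ is a terminal complete intersection. Let $p,p'\in R$ be nonzero and coprime, and put
$$R'=R[s,s',y,z]/(yz-sp-s'p').$$
Then $R'$ is factorial and $\Spec R'$ is a terminal complete intersection. Coprime elements of $R$ remain coprime in $R'$, and $y$ is coprime to every nonzero element of $R$.
\end{lem}

\begin{proof}
The element $\pi=sp+s'p'$ is prime in $S=R[s,s']$. The ring $R'$ is a domain and a free $S$-module, and flatness preserves coprimality. The quotient $R'/(y)=(S/\pi)[z]$ is a domain which contains $R$. So $y$ is prime and divides no nonzero element of $R$. Since $R'[y^{-1}]=S[y,y^{-1}]$ is factorial, $R'$ is factorial by Nagata's criterion.

Put $Z=\Spec S$ and $Z'=\Spec R'$. Let $\Omega$ be a generator of the canonical sheaf of $Z$. Then $\Omega\wedge dy/y$ generates the canonical sheaf of $Z'$. The function $y$ makes $Z'$ birational to $Z\times\PP^1$, where this form has divisor $-\partial$, with $\partial=Z\times\{0,\infty\}$. So $Z'$ and the pair $(Z\times\PP^1,\partial)$ have the same log discrepancies.

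Let $E$ be an exceptional divisor over $Z'$. If its centre meets the smooth locus of $Z'$, then $A_{Z'}(E)\ge2$. Suppose that it does not. As $\pi$ is reduced, $Z'$ is smooth above the complement of a closed subset of codimension at least $2$ in $Z$. Hence $\ord_E$ restricts on $\C(Z)$ to $r\ord_{E'}$, where $r\ge1$ is an integer and $E'$ is an exceptional divisor over $Z$. Let $\widetilde Z$ be a resolution of $Z$ on which $E'$ appears. Above the generic point of $E'$, the pair $(\widetilde Z\times\PP^1,\ \partial+E'\times\PP^1)$ is log canonical, and the crepant pullback of $(Z\times\PP^1,\partial)$ has boundary $\partial+(1-A_Z(E'))\,E'\times\PP^1$. Therefore $A_{Z'}(E)\ge rA_Z(E')\ge2$.
\end{proof}

\begin{prop}\label{tower}
Let $\rho\ge2$ and $q\ge2$. There is a locally factorial, terminal Fano variety $X$ of Picard number $\rho$ and dimension
$$d=3k+6+(\rho-2)(6k+1)+q$$
such that $(-K_X)^d\ge a^{\,q\,k^{\rho-1}}$. It is a complete intersection in a smooth projective toric variety.
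\end{prop}

\begin{proof}
Step 1. We construct a ring graded by $\Z^\rho$. Let $H_1,\dots,H_\rho$ be the standard basis, and put $M_i=a^{k^i}$. We define rings $R_1\subset\dots\subset R_{\rho-1}$, together with coprime elements $e_i,e_i'\in R_i$ of degree $H_i-M_iH_{i+1}$.

The ring $R_1$ is that of Proposition~\ref{hypersurface}. A variable of weight $w$ is given the degree $H_1-wH_2$, and $s_1,s_2,s_3$ are given the degree $H_1$. The equation is homogeneous. We take $e_1=x_k$ and $e_1'=x_{k+1}$.

For $2\le i\le\rho-1$, write $M=M_{i-1}$, $e=e_{i-1}$ and $e'=e_{i-1}'$. The ring $R_i$ is obtained from $R_{i-1}$ by adjoining two variables $y_0,y_0'$ and then, for $j=1,\dots,k$ in turn, eight new variables subject to
\begin{align*}
y_jz_j&=s_{j1}\,e\,y_{j-1}^{M}+s_{j2}\,e'\,(y_{j-1}')^{M},\\
y_j'z_j'&=s_{j3}\,e\,y_{j-1}^{M}+s_{j4}\,e'\,(y_{j-1}')^{M}.
\end{align*}
The degrees are
$$\deg y_j=\deg y_j'=H_i-M^jH_{i+1},\qquad\deg z_j=\deg z_j'=H_{i-1},\qquad\deg s_{jl}=H_i.$$
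Both equations are homogeneous of degree $H_{i-1}+H_i-M^jH_{i+1}$. By induction on $j$, the elements $e,e',y_{j-1},y'_{j-1}$ are pairwise coprime and Lemma~\ref{suspension} applies to each equation. We take $e_i=y_k$ and $e_i'=y_k'$, which have the required degree because $M^k=M_i$.

Finally, let $R$ be the polynomial ring over $R_{\rho-1}$ in $q+1$ variables of degree $H_\rho$. It is factorial, and $Y=\Spec R$ is a terminal complete intersection of dimension
$$(3k+7)+(\rho-2)(6k+2)+(q+1)=d+\rho.$$

Step 2. We take the quotient. Every variable has degree $H_i-wH_{i+1}$ for some $i$ and some $w\ge0$, where $H_{\rho+1}=0$; call $i$ its level. Consider the open subset of affine space where, at each level, some variable is nonzero. The torus $(\C^*)^\rho$ acts freely on it, and the quotient $\mathbf P$ is a tower of projective bundles over $\PP^q$. By descending induction on $i$, each class $H_i$ is base point free on $\mathbf P$. Since $H_i$ is relatively ample at the $i$-th stage, every combination of $H_1,\dots,H_\rho$ with positive coefficients is ample.

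Let $Y^\circ$ be the intersection of $Y$ with this open set, and let $X=Y^\circ/(\C^*)^\rho\subset\mathbf P$. It is a complete intersection of dimension $d$. The torsor $Y^\circ\to X$ is Zariski locally trivial, so $X$ is locally factorial and terminal.

Each level contains two variables that are coprime in $R$, so $Y\setminus Y^\circ$ has codimension at least $2$ in $Y$. Some linear form on $\Z^\rho$ is positive on the degrees of all the variables, so the units of $R$ are constant. Thus $Y^\circ$ has trivial Picard group and only constant units. It follows that $\Pic X=\Z^\rho$.\\

Step 3. We compute the canonical class. By adjunction, $-K_X$ is the sum of the degrees of the variables minus the sum of the degrees of the equations. The ring $R_1$ has $3k+8$ variables and an equation of degree $3k+2$. The weights of the variables add up to the weight of the equation plus $2$. So $R_1$ contributes $6H_1-2H_2$.

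In passing from $R_{i-1}$ to $R_i$, each equation cancels the two variables on its left-hand side. There remain $y_0$, $y_0'$ and the $s_{jl}$, which contribute $(4k+2)H_i-2H_{i+1}$. The last variables contribute $(q+1)H_\rho$. In total,
$$L=-K_X=6H_1+4k\,(H_2+\dots+H_{\rho-1})+(q-1)H_\rho,$$
which is ample.\\

Step 4. We estimate the degree. The class $L-H_{\rho-1}$ is base point free, and $e_{\rho-1}$ is a nonzero section of $H_{\rho-1}-M_{\rho-1}H_\rho$. So $L-M_{\rho-1}H_\rho$ is effective on $X$. As $L$ and $H_\rho$ are nef,
$$L^{d-j}\cdot H_\rho^{\,j}\ge M_{\rho-1}\;L^{d-j-1}\cdot H_\rho^{\,j+1}\qquad(0\le j<q).$$
The class $H_\rho$ defines a surjection $X\to\PP^q$, so $L^{d-q}\cdot H_\rho^{\,q}\ge1$. Hence $L^d\ge M_{\rho-1}^{\,q}=a^{\,q\,k^{\rho-1}}$.
\end{proof}

\begin{ex}
For $\rho=2$, the variety $X$ is a hypersurface in a projective bundle over $\PP^q$. With $q=3k$ it has dimension $6k+6$ and degree at least $k^{3k^2/2}$. For large $k$ this exceeds Pasquier's bound $d!\,d^{2d+n}$, whatever the value of $n\le d$.
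\end{ex}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $d\ge56\rho$ and $m=d/(56\rho)$. Take $a=\lfloor2\sqrt m\rfloor$, so that $a\ge2$ and $m\le k\le4m$. Then
$$3k+6+(\rho-2)(6k+1)\le7k\rho\le d/2.$$
So Proposition~\ref{tower} applies in dimension $d$ with some $q\ge d/2\ge2k$, and gives
$$(-K_X)^d\ge a^{2k^\rho}=k^{k^\rho}\ge m^{m^\rho}.$$

For the last assertion, let $d\ge20$ and take $a=2$ and $\rho=2+\lfloor(d-20)/25\rfloor$. Then $d=18+25(\rho-2)+q$ with $q\ge2$, and $\rho-1\ge(d-19)/25$. The degree is at least $2^{2\cdot4^{\rho-1}}\ge2^{2^{d/25}}$.
\end{proof}

\end{document}
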